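\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbb U}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Crossing probabilities for the Gaussian free field with zero boundary conditions via sign changes on its level lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the probability that the region where a two-dimensional Gaussian free field (GFF) with zero boundary conditions lies above a given height joins two opposite sides of a conformal rectangle. This analogue of Cardy's formula is a single integral of a Fredholm determinant built from the Hilbert transform. It follows from a description of the whole law of the number of crossings, which is a shifted sum of independent Bernoulli variables and whose generating function is a Painlev\'e VI tau-function of the cross-ratio. We also show that the level lines that start from a boundary interval land on a determinantal point process. The proofs are based on reversing the height gaps of boundary-touching level lines, an operation that Qian and Werner used to couple the GFFs with zero and with free boundary conditions.
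\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cardy's formula \cite{Cardy}, proved by Smirnov \cite{Smirnov} on the triangular lattice, gives the probability that critical percolation joins two opposite sides of a conformal rectangle. The same question can be asked about the Gaussian free field (GFF). By the work of Schramm and Sheffield \cite{SS1,SS2} (see also Dub\'edat \cite{Dub1}), this field has level lines, which are SLE$_4$-type curves across which it jumps by a height gap $2\lambda$. One can therefore ask whether the region that lies above a given level crosses the rectangle.

Exact answers are known when the boundary values are tuned to the height gap. If they alternate between $\lambda$ and $-\lambda$, then finitely many level lines meet the boundary. Their connection probabilities were found by Peltola and Wu \cite{PW}, and agree with those computed by Kenyon and Wilson \cite{KW} for double dimers. This has been extended to the metric graph GFF by Liu and Wu \cite{LW}, to larger jumps by Karrila, Peltola and Schoug \cite{KPS}, and to annuli by Huang, Liu and Wu \cite{HLW}.

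The GFF with zero boundary conditions is not covered by these results. Its level lines with height in $(-\lambda,\lambda)$ bounce on the boundary, and form an infinite family of arcs known as an arc loop ensemble (ALE) \cite{ASW,AS}. Following the level line from one corner of the rectangle then leads to a partial differential equation in two cross-ratios, instead of the ordinary differential equation that gives Cardy's formula. Ding, Wirth and Wu \cite{DWW} showed that the crossing probability of the discrete GFF with zero boundary conditions stays away from $0$ and $1$, but their exact formula concerns alternating boundary values. Lis, Rey and Ryan \cite{LRR} computed laws of numbers of arcs in double-dimer models related to the ALE, including the number of arcs that join two pieces of the boundary when no arc ends on the other pieces. To our knowledge, no formula was available for zero boundary conditions, even in the continuum. The goal of the present paper is to provide one. We will:

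\medbreak
{\em (1) Compute the crossing probability of the continuum GFF with zero boundary conditions, for every conformal rectangle and every height in $(-\lambda,\lambda)$.} We will in fact determine the law of the number of crossings.

\medbreak
{\em (2) Show that the generating function of this number solves the sixth Painlev\'e equation in the cross-ratio.} The closest earlier result of this type is due to Dub\'edat \cite{Dub2}, who related isomonodromic tau-functions to the way in which CLE$_4$ loops surround interior points.

\medbreak
{\em (3) Show that the arcs that start from a given boundary interval end on a determinantal point process with an explicit kernel.}

\medbreak
The starting point is the observation of Qian and Werner \cite{QW} that one can change the boundary conditions of a GFF by changing the signs of the height gaps on its boundary-touching level lines, without moving these lines. They sample all the signs afresh, and obtain free boundary conditions. Here, we reverse the signs of the lines that start in a prescribed set. For alternating boundary values, the cost of this operation is a squared minor of a unitary Cauchy matrix; this finite identity is essentially contained in \cite{KW,PW}. We then use it for zero boundary conditions, by noting that the ALE produces alternating boundary values when it is explored in a thin layer along the boundary. When the layer shrinks, the Cauchy matrix becomes a Hilbert transform, and the crossing event can be read off from the difference between two diverging counts.

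Section \ref{S2} collects the facts about level lines that we use. The results are stated and discussed in Section \ref{S3}. Items (1) and (3) are proved in Section \ref{S4}, and item (2) in Section \ref{S5}. We end with some remarks and open questions.

\section{Background: The ALE at a given height}
\label{S2}

By conformal invariance, we can work in the unit disc $\U$. We write $(x,y)$ for the open interval of $\partial\U$ that goes counterclockwise from $x$ to $y$, and $\ell$ for the uniform probability measure on $\partial \U$. Let $\Gamma$ be a GFF in $\U$ with zero boundary conditions, normalized so that its covariance behaves like $-(2\pi)^{-1}\log|\zeta-\zeta'|$ near the diagonal. Then $\lambda=\sqrt{\pi/8}$. Throughout the paper, we fix
$$u\in(-\lambda,\lambda),\qquad \theta:=\frac{\pi u}{2\lambda}\in\Big(-\frac\pi2,\frac\pi2\Big),$$
and we look at the level $0$ of $\Gamma+u$, that is, at the level $-u$ of $\Gamma$.

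Recall that a random closed set $\cB$ is local if it comes with a random harmonic function $h_\cB$ on $\U\setminus\cB$ such that, given $(\cB,h_\cB)$, the field $\Gamma+u$ in $\U\setminus\cB$ is the sum of $h_\cB$ and of a GFF with zero boundary conditions. It is thin if it carries no mass of the field, which is the case for locally finite unions of SLE$_4$-type curves. All our local sets contain $\partial\U$ and are connected. It is shown in \cite{ASW} that there is exactly one such thin local set $\cA$ for which $h_\cA$ takes its values in $\{-\lambda,\lambda\}$, and that it is a function of $\Gamma$. This is the ALE. The components of its complement are the cells, and a cell is positive or negative according to the sign of $h_\cA$. We will use the following facts, for which we refer to \cite{SS2,WW,ASW,AS} and to \cite[Section 2]{QW}.

\medbreak
(a) The set $\cA\cap\U$ is a countable union of simple arcs with disjoint closures, each of which joins two distinct points of $\partial\U$. A compact subset of $\U$ meets only finitely many arcs. Each arc has a positive cell on one side and a negative cell on the other. We orient it so that the positive cell is on its right, which defines its initial and final ends.

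(b) Almost surely, a given point of $\partial\U$ is not the end of an arc, and is surrounded by arbitrarily small arcs.

(c) The level line from $x\in\partial\U$ to $y\in\partial\U$ is contained in $\cA$. It runs through the arcs that separate $x$ from $y$ one after the other, and in between it follows the boundaries of the cells that lie between these arcs, always respecting the orientation. If this curve or its time-reversal is stopped when it hits a given closed disc, one gets a local set determined by $\Gamma$.

(d) The closure of a countable union of local sets determined by $\Gamma$ is a local set. If $\cB\subset\cA$ is such a set, then $h_\cB$ is the conditional expectation of $h_\cA$, and $h_\cB-h_\cA$ tends to $0$ at the points of $\cB\cap\U$ that are at positive distance from $\cA\setminus\cB$.

\medbreak
We will also need the GFF with alternating boundary values. Let $x_1,y_1,\dots,x_n,y_n$ be distinct points in counterclockwise order, which we call marked points. Put $\eps_p=1$ if $p$ is one of the $x_i$ and $\eps_p=-1$ if it is one of the $y_i$. Take boundary values $\lambda$ on the positive intervals $(x_i,y_i)$, and $-\lambda$ elsewhere. Then (see \cite{WW,PW}):

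\medbreak
(e) The level lines from $x_1,\dots,x_n$ are disjoint simple curves. The line from $x_i$ ends at $y_{\pi(i)}$ for a random permutation $\pi$, and has no other point on the boundary. Given one line, the fields on its two sides are independent GFFs whose boundary values alternate at the remaining marked points. In half-plane coordinates, the Loewner chain $(g_t)$ of the line from $x_1$ is driven by
\begin{equation}\label{drive}
dw_t=2\,db_t+\sum_{p\ne x_1}\frac{2\eps_p\,dt}{w_t-g_t(p)},
\end{equation}
where $b$ is a Brownian motion and the sum is over the marked points.

\section{The crossing formula: Statement and consequences}
\label{S3}

Fix four points $a_1,a_2,a_3,a_4$ in counterclockwise order on $\partial\U$. They define the sides $S_k=(a_k,a_{k+1})$, with $a_5=a_1$, and the cross-ratio
$$\chi:=\frac{|a_2-a_3|\,|a_4-a_1|}{|a_1-a_3|\,|a_2-a_4|}\in(0,1).$$
We say that a cell touches $S_k$ if one of the arcs on its boundary has an end in $S_k$. The {\em crossing event} is the event that some positive cell touches both $S_2$ and $S_4$. It is more convenient to study the integer
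\begin{equation}\label{defXi}
\begin{split}
\Xi:={}&\#\{\text{positive cells that touch $S_2$ and $S_4$}\}\\
&-\#\{\text{positive cells that touch $S_1$ and $S_3$, but neither $S_2$ nor $S_4$}\}.
\end{split}
\end{equation}
By planarity, at most one of these two terms is non-zero. Hence the crossing event is $\{\Xi\ge1\}$, and on this event $\Xi$ is the number of positive crossings. On the complementary event, $1-\Xi$ is the number of negative cells that join $S_1$ to $S_3$.

Let $\Pi_+$ and $\Pi_-$ be the projections of $L^2(\ell)$ on the Fourier modes $k\ge0$ and $k<0$. Define the two overlapping intervals $A:=(a_1,a_3)$ and $B:=(a_2,a_4)$, and the operators
$$C:=e^{-i\theta}\Pi_+-e^{i\theta}\Pi_-,\qquad K:=1_A\,C^*\,1_B\,C\,1_A.$$
The operator $C$ is unitary, so that $0\le K\le1$. When $u=0$, it is a version of the Hilbert transform on the circle. Finally, set
\begin{equation}\label{defm}
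m:=\frac12+\frac{\theta+\sin\theta\cos\theta}{\pi}+\frac{\cos^2\theta}{\pi^2}\log\frac{\chi}{1-\chi}.
\end{equation}

\begin{theorem}[The crossing formula]\label{main}
The operator $K-K^2$ is of trace class. Let $(\kappa_j)$ be the eigenvalues of $K$ in $(0,1)$, repeated according to multiplicity, and let $(\xi_j)$ be independent Bernoulli variables with means $(\kappa_j)$. Then $\Xi$ has the law of $m-\sum_j(\xi_j-\kappa_j)$. Equivalently, for all $s\in\C$,
\begin{equation}\label{laplace}
\E[e^{-s\Xi}]=e^{-sm}D(s),\qquad\text{where }D(s):=\det\big[(1+(e^s-1)K)\,e^{-sK}\big].
\end{equation}
In particular, the probability of the crossing event is
\begin{equation}\label{cardy}
\PP[\Xi\ge1]=\frac12+\frac1{2\pi}\int_0^\pi\frac{\im\big(e^{it(m-1/2)}D(-it)\big)}{\sin(t/2)}\,dt.
\end{equation}
\end{theorem}

The function $\kappa\mapsto(1+(e^s-1)\kappa)e^{-s\kappa}-1$ is entire and vanishes at $0$ and $1$, so that $D(s)$ is an ordinary Fredholm determinant. When $u=0$, the $\kappa_j$ are the squared singular values of a truncated Hilbert transform between two overlapping intervals. This operator appears in tomography. Al-Aifari and Katsevich \cite{AK} diagonalized it by means of a Sturm--Liouville problem, and showed that its singular values accumulate at both $0$ and $1$. In Theorem \ref{main}, these two ends of the spectrum produce the two tails of $\Xi$.

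Let us note two direct consequences. The law of $\Xi$ is log-concave, being a limit of laws of shifted sums of independent Bernoulli variables. Moreover, since $|1_{k\ge1}-k|\le k(k-1)/2$ for every integer $k$, the elementary expression \eqref{defm} approximates the crossing probability:
$$\big|\PP[\Xi\ge1]-m\big|\le\tfrac12\big(\tr(K-K^2)+m^2-m\big).$$

The role played in percolation by the hypergeometric equation is played here by a Painlev\'e equation:

\begin{theorem}\label{pvi}
For every $z>0$, the quantity $\tau(\chi):=\E[z^{\Xi}]$ is a smooth function of $\chi\in(0,1)$, and $\sigma:=\chi(\chi-1)\tau'/\tau$ satisfies
\begin{equation}\label{sigma}
\big(\chi(\chi-1)\sigma''\big)^2=-4\,\sigma'\,(\chi\sigma'-\sigma)\,\big((\chi-1)\sigma'-\sigma\big).
\end{equation}
\end{theorem}

This is the $\sigma$-form of Painlev\'e VI \cite{JM}, with all four parameters equal to $0$. Note that the equation involves neither $u$ nor $z$. These two numbers only select the solution.

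Our last result is easiest to state in the upper half-plane.

\begin{proposition}\label{dpp}
Consider the ALE in the upper half-plane. The set of all $t\in\R$ such that some arc has its initial end on the negative half-line and its final end at $e^t$ is a determinantal point process, with kernel
$$\frac{\cos^2\theta}{\pi^2}\,\frac{t-t'}{2\sinh((t-t')/2)}.$$
\end{proposition}

Kernels of this form appear in the work of Borodin and Olshanski \cite{BO} on the infinite symmetric group. The Fourier transform of ours is $\cos^2\theta/\cosh^2(\pi k)$, and
$$-\frac1{2\pi}\int_\R\log\Big(1-\frac{\cos^2\theta}{\cosh^2(\pi k)}\Big)dk=\Big(\frac12-\frac{|\theta|}\pi\Big)^2.$$
For $u=0$, one recognizes the exponent $1/4$ that corresponds to the known dimension $3/4$ of the intersection of a cell with the boundary (see \cite[Section 2]{QW}).

\section{Proof of the crossing formula}
\label{S4}

We first treat alternating boundary values, then explain how they arise in the ALE, and finally pass to the limit.

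Consider marked points as in (e). Let $h$ be the bounded harmonic function with the corresponding boundary values, put $\vartheta:=\pi h(0)/(2\lambda)$, and define
$$\Phi(\zeta):=e^{i\vartheta}\prod_{i=1}^n\frac{1-\bar y_i\zeta}{1-\bar x_i\zeta}.$$
The argument of $\Phi$ is $\pi h/(2\lambda)$, so that $\Phi$ and $1/\Phi$ have positive real parts in $\U$. Hence there are probability measures $\mu$ on the $x_i$ and $\nu$ on the $y_j$ such that
\begin{equation}\label{herglotz}
\Phi(\zeta)=i\sin\vartheta+\cos\vartheta\int\frac{x+\zeta}{x-\zeta}\,d\mu(x),\qquad
\frac1{\Phi(\zeta)}=-i\sin\vartheta+\cos\vartheta\int\frac{y+\zeta}{y-\zeta}\,d\nu(y).
\end{equation}
Comparing residues, their atoms are given by
\begin{equation}\label{atoms}
2\cos\vartheta\,\mu_i=\frac{\prod_j|x_i-y_j|}{\prod_{k\ne i}|x_i-x_k|},\qquad
2\cos\vartheta\,\nu_j=\frac{\prod_i|y_j-x_i|}{\prod_{k\ne j}|y_j-y_k|}.
\end{equation}
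Let $\hat C:L^2(\mu)\to L^2(\nu)$ be the operator with kernel $2\cos\vartheta/(1-\bar xy)$. It is unitary, as in Clark's theory \cite{Clark}. Indeed, \eqref{herglotz} gives
$$\int\frac{4\cos^2\vartheta\,d\mu(x)}{(1-\bar x\zeta)(1-x\bar\zeta')}=2\cos\vartheta\,\frac{\Phi(\zeta)+\overline{\Phi(\zeta')}}{1-\zeta\bar\zeta'},$$
and when $\zeta\to y_j$ and $\zeta'\to y_k$ radially, the right-hand side tends to $1_{j=k}/\nu_j$. Since $\Phi$ vanishes at the $y_j$, we also have $\hat C1=e^{-i\vartheta}$. Therefore, for every smooth function $f$ on $\partial\U$,
\begin{equation}\label{LT}
\hat Cf(y)=e^{-i\vartheta}f(y)+2\cos\vartheta\int\frac{f(x)-f(y)}{1-\bar xy}\,d\mu(x)
\end{equation}
(such representations are studied in \cite{LT}). The same formula holds for $\hat C^*$, with $(-\vartheta,\nu)$ in place of $(\vartheta,\mu)$. We write $\hat C_{J,I}$ for the submatrix of $\hat C$ with rows $J$ and columns $I$, in the orthonormal bases given by the atoms.

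\begin{lemma}\label{finite}
If $I$ and $J$ are subsets of $\{1,\dots,n\}$ of the same size, then $\PP[\pi(I)=J]=|\det\hat C_{J,I}|^2$. Consequently, for all functions $\alpha$ and $\beta$ on $\partial\U$,
\begin{equation}\label{gen}
\E\prod_{i=1}^n\big(1+\alpha(x_i)\beta(y_{\pi(i)})\big)=\det(1+\alpha\,\hat C^*\beta\,\hat C).
\end{equation}
\end{lemma}

As mentioned above, this is a form of the identities of \cite{KW,PW}. We include a short proof, which shows where the signs are reversed.

\begin{proof}
Let $E:=\{x_i:i\in I\}\cup\{y_j:j\in J\}$. By \eqref{atoms} and Cauchy's determinant formula,
$$|\det\hat C_{J,I}|^2=R:=\prod_{p\in E,\ q\notin E}|p-q|^{-\eps_p\eps_q},$$
where $p$ and $q$ are marked points. This M\"obius invariant quantity is the factor by which the partition function $\prod_{\{p,q\}}|p-q|^{\eps_p\eps_q/2}$ changes when the height gaps at the points of $E$ are reversed. Since $\hat C$ is unitary, the Cauchy--Binet formula shows that the sum of $R$ over $J$ is $1$. It is therefore enough to prove that $\PP[\pi(I)=J]\le R$, which we do by induction on $n$. Both sides are unchanged if $E$ is replaced by its complement, so we can assume that $x_1\notin E$.

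We use half-plane coordinates, and trace the line from $x_1$. Let $R_t$ be the value of $R$ for the points $w_t$ and $g_t(p)$, $p \ne x_1$. By \eqref{drive} and It\^o's formula,
$$d\log R_t=2s_t\,db_t-2s_t^2\,dt,\qquad s_t:=\sum_{p\in E}\frac{\eps_p}{g_t(p)-w_t}.$$
So $R_t$ is a positive local martingale; weighting by it changes $\eps_p$ into $-\eps_p$ in \eqref{drive} for all $p\in E$. Let $R_*$ be its limit when the line reaches its final point $y_{\pi(1)}$. By Fatou's lemma, $\E[R_*]\le R$.

Let $\mathcal H$ be the event that $y_{\pi(1)}\notin E$ and that on each side of the line, $E$ contains as many $x_i$ as $y_j$. It contains the event $\{\pi(I)=J\}$. On $\mathcal H$, we can group the marked points into pairs $(x,y)$ in such a way that one pair is made of the tip and of $y_{\pi(1)}$, and that every other pair lies on one side of the line, and either in $E$ or in its complement. Then $R_t$ is the product of the cross-ratios
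$$\frac{|x-y'|\,|y-x'|}{|x-x'|\,|y-y'|}$$
of the images of a pair $(x,y)$ in $E$ and of a pair $(x',y')$ outside $E$. If the two pairs lie on the same side, this cross-ratio converges to its value in the corresponding component. Otherwise it tends to $1$, because the small circles around $y_{\pi(1)}$ show that the extremal distance between two boundary intervals containing the two pairs tends to infinity. Hence, on $\mathcal H$, $R_*$ is the product of the values of $R$ in the two components. By (e) and the induction hypothesis, this is at least the conditional probability that $\pi(I)=J$ given the line. Taking expectations gives the desired inequality.

Finally, both sides of \eqref{gen} expand into $\sum_{I,J}|\det\hat C_{J,I}|^2\prod_{I}\alpha(x_i)\prod_J\beta(y_j)$.
\end{proof}

The $n$ lines cut the disc into positive and negative regions. Suppose that the $a_k$ are not marked points, and that each side $S_k$ contains a marked point. We can then define $\Xi$ by \eqref{defXi}, with regions in place of cells. Let $n_2$ be the number of positive intervals that meet $S_2$, and let $N$ be the number of lines that start in $A$ and end in $B$.

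\begin{lemma}\label{count}
One has $\Xi=n_2-N$.
\end{lemma}

\begin{proof}
Each positive interval and each line is on the boundary of exactly one positive region $O$, so that we can compute the contribution of each $O$ to $n_2-N$. The lines that bound $O$ correspond to the gaps $(y,x)$ between its consecutive boundary intervals. Such a line is counted in $N$ when $y\in B$ and $x\in A$. In that case, the gap is either contained in $S_2$, or contains $S_4$.

Suppose that $k\ge1$ intervals of $O$ meet $S_2$. Then there are $k-1$ gaps of the first kind, and there is one counted gap of the second kind if and only if $O$ misses $S_4$. The contribution is thus $1$ if $O$ touches $S_4$, and $0$ otherwise. Suppose now that $O$ misses $S_2$. Then there is no gap of the first kind, and there is one counted gap of the second kind if and only if $O$ misses $S_4$ and touches both $S_1$ and $S_3$. This gives \eqref{defXi}.
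\end{proof}

Put $\hat K:=1_A\hat C^*1_B\hat C1_A$ and $\hat m:=n_2-\tr\hat K$. Taking $\alpha=(e^s-1)1_A$ and $\beta=1_B$ in \eqref{gen}, we get that for alternating boundary values,
\begin{equation}\label{finitelaplace}
\E[e^{-s\Xi}]=e^{-sn_2}\det(1+(e^s-1)\hat K)=e^{-s\hat m}\det\big[(1+(e^s-1)\hat K)e^{-s\hat K}\big].
\end{equation}

\medbreak
We now come back to the field $\Gamma+u$. For all but countably many $r<1$, almost surely no arc of $\cA$ is at distance exactly $r$ from the origin, and we only consider such values of $r$. Call an arc {\em large} if it meets $r\U$, and {\em small} otherwise. There are finitely many large arcs. Each of them has two {\em strands}, which are its portions between one of its ends and the first point, or {\em tip}, at which it reaches $r\partial\U$ from that end. Let $\cB_r$ be the union of $\partial\U$, of the small arcs and of the strands. Let $U_r$ be the component of $\U\setminus\cB_r$ that contains $r\U$, and let $\psi_r:U_r\to\U$ be the conformal map with $\psi_r(0)=0$ and $\psi_r'(0)>0$.

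\begin{lemma}\label{layer}
The set $\cB_r$ is local. Given $(\cB_r,h_{\cB_r})$, and if there are large arcs, the field in $U_r$ is a GFF whose boundary values alternate between $\lambda$ and $-\lambda$ at the tips, and its level lines from the tips are the remaining portions of the large arcs. Moreover, almost surely along some sequence $r\to1$, the function $h_{\cB_r}\circ\psi_r^{-1}$ tends to $u$ locally uniformly, and for each end $e$ of an arc, the image under $\psi_r$ of the corresponding tip tends to $e$.
\end{lemma}

\begin{proof}
Consider the level lines between the points of a countable dense subset of $\partial\U$, and their time-reversals, all stopped when they hit $r\overline\U$. By (c), they are contained in $\cB_r$. Conversely, a small arc is traced by any such line that starts on its side away from $r\U$ and aims at the other side. Let $e$ be the initial end of a large arc, and take $x$ so close to $e$ that no large arc has an end between $x$ and $e$. By (c), a line from $x$ to the other side of this arc traces only small arcs before it reaches $e$, and it then traces the strand. Final ends are treated in the same way with the time-reversals. By (d), $\cB_r$ is therefore local, and $|h_{\cB_r}|\le\lambda$.

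By (b) and Fubini's theorem, almost every point of $\partial\U$ is separated from $r\U$ by a small arc, so that $\partial\U$ has zero harmonic measure in $U_r$. By (d), the boundary value of $h_{\cB_r}$ along a strand or a small arc is that of $h_\cA$ in the adjacent cell. No arc separates two of the pieces of $\partial U_r$ that lie between two consecutive tips, so that they are all adjacent to the same cell. The two sides of a strand have opposite signs. This proves that the boundary values alternate at the tips. The other components of $\U\setminus\cB_r$ are cells. If we add to $\cB_r$ the level lines from the tips, we thus get a thin local set whose harmonic function takes the values $\pm\lambda$. By uniqueness, this set is $\cA$.

For $|\zeta|<r'<r$, the variable $h_{\cB_r}(\zeta)$ is a conditional expectation of the average of $\Gamma+u$ on $r'\partial\U$ against the harmonic measure seen from $\zeta$. This average tends to $u$ in $L^2$ as $r'\to1$. Since the harmonic functions $h_{\cB_r}$ are bounded, they converge to $u$ locally uniformly, almost surely along a subsequence. Since $r\U\subset U_r\subset\U$, the maps $\psi_r$ tend to the identity locally uniformly. Finally, the tip that corresponds to $e$ tends to $e$, and it can be reached radially in $U_r$. By Beurling's estimate, the last portion of length $\delta$ of this radius has an image of diameter $O(\sqrt\delta)$, uniformly in $r$. The last claim follows.
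\end{proof}

We take the images of the tips under $\psi_r$ as marked points. They are in the same cyclic order as the corresponding ends, and by (b), the ends of the arcs are dense in $\partial\U$. Hence, for $r$ close to $1$, each side contains an end of a large arc, and we can choose corners $a_k^r\to a_k$ that divide the marked points in the same way as the $a_k$ divide these ends.

When this is the case, the value of $\Xi$ for the marked points is that of the ALE. Indeed, a small arc cannot separate two large ones. Each region cut out by the large arcs therefore contains exactly one cell that is adjacent to large arcs, and this cell touches the same sides as the region. Every other cell lies beyond a small arc, and thus between two consecutive ends of large arcs, so that it cannot touch two opposite sides.

The conditional Laplace transform of $\Xi$ given $(\cB_r,h_{\cB_r})$ is then given by \eqref{finitelaplace}. What remains is deterministic.

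\begin{lemma}\label{limit}
The operator $K-K^2$ is of trace class. Consider a sequence of alternating boundary values whose harmonic extensions converge to $u$ locally uniformly, together with corners that converge to $a_1,\dots,a_4$. Then for each $s\in\C$, the right-hand side of \eqref{finitelaplace} converges to $e^{-sm}D(s)$.
\end{lemma}

\begin{proof}
We omit the index of the sequence. The assumption implies that $\vartheta\to\theta$ and that $\Phi\to e^{i\theta}$ locally uniformly. By \eqref{herglotz}, $\mu$ and $\nu$ converge weakly to $\ell$. Also, the indicator function of the union of the positive intervals converges weakly to the constant $1/2+\theta/\pi$.

Choose a cyclically monotone map $T$ of the circle that sends $\ell$ to $\mu$ and converges uniformly to the identity. Then $f\mapsto f\circ T$ identifies $L^2(\mu)$ with a space of step functions in $L^2(\ell)$. We do the same for $\nu$, and we extend all operators by $0$ on the orthogonal complements of these spaces. We then have the following three facts.

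(i) Multiplications by the indicator functions of converging intervals, and by continuous functions, converge strongly.

(ii) $\hat C\to C$ and $\hat C^*\to C^*$ strongly. Indeed, for smooth $f$, the right-hand side of \eqref{LT} converges uniformly to the same expression with $(\theta,\ell)$ in place of $(\vartheta,\mu)$. For $f(x)=x^k$, this expression is $e^{-i\theta}f$ if $k\ge0$ and $(e^{-i\theta}-2\cos\theta)f=-e^{i\theta}f$ if $k<0$, so it is $Cf$.

(iii) An operator with a fixed smooth kernel converges in trace norm, as one sees by expanding the kernel in a Fourier series. Trace-norm convergence is preserved under multiplication by operators that converge strongly together with their adjoints \cite{Simon}. In particular, $1_W\hat C1_{W'}$ converges in trace norm when $W$ and $W'$ converge to intervals at positive distance from each other, and so does $f\hat C-\hat Cf$ when $f$ is smooth.

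Put $P:=1_A$ and $Q:=\hat C^*1_B\hat C$. Let $f$ be a fixed mollification of the indicator function of the limiting interval $(a_1,a_3)$. Then
$$P=f+p_1+p_3,$$
where the functions $p_1$ and $p_3$ are supported in small intervals $W_1\ni a_1$ and $W_3\ni a_3$. Note that $W_1$ is away from $B$, and that $W_3$ is away from the complement of $B$. By (iii), the three operators
$$p_1Q,\qquad p_3(1-Q),\qquad \Delta:=\hat C^*f\hat C-f$$
converge in trace norm. Since $\hat C^*f\hat C$ commutes with $Q$, we have $[f,Q]=-[\Delta,Q]$. Hence $[P,Q]$ converges in trace norm, and so does $\hat K-\hat K^2=P[P,Q]QP$. Its limit is $K-K^2$, because $\hat K\to K$ strongly. The operator whose determinant appears last in \eqref{finitelaplace} is of the form $1+(\hat K-\hat K^2)\varphi(\hat K)$ for an entire function $\varphi$. This determinant therefore converges to $D(s)$.

It remains to prove that $\hat m\to m$. We have
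$$\tr\hat K=\tr PQ=\sum_{y_j\in B}f(y_j)-\tr\Delta Q+\tr p_1Q+\sum_ip_3(x_i)-\tr p_3(1-Q).$$
On the other hand, $n_2=\sum_j1_{S_2}(y_j)+\iota$, where $\iota=1$ if the third corner lies in a positive interval, and $\iota=0$ otherwise. Since $1_{S_2}-f1_B=p_3$, we get
\begin{equation}\label{mean}
\hat m=\Big(\iota+\sum_i\big(p_3(y_i)-p_3(x_i)\big)\Big)+\tr\Delta Q-\tr p_1Q+\tr p_3(1-Q).
\end{equation}
The function $p_3$ jumps by $-1$ at the third corner, and its derivative is $-f'$ elsewhere in $W_3$. So the first term is the integral of $-f'$ over the part of $W_3$ that is covered by positive intervals, and it converges to $1/2+\theta/\pi$. The three traces converge as well, so that $\hat m$ has a limit. The limits of the last two are $O(|W_1|+|W_3|)$, since the kernel of $C$ is bounded away from the diagonal. With $g:=1_{(a_2,a_4)}$, the limit of $\tr\Delta Q$ is $\tr[(f-CfC^*)g]$, and
$$f-CfC^*=(1+e^{-2i\theta})\,\Pi_+f\Pi_-+(1+e^{2i\theta})\,\Pi_-f\Pi_+.$$
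In terms of Fourier coefficients, this limit is thus $2\re[(1+e^{-2i\theta})\omega]$, where $\omega:=\sum_{k>0}kf_kg_{-k}$. We have $\im\omega=-(4\pi)^{-1}\int f'g=(4\pi)^{-1}$. When the mollification is removed,
$$\re\omega\longrightarrow\frac1{4\pi^2}\re\sum_{k>0}\frac{(\bar a_1^k-\bar a_3^k)(a_2^k-a_4^k)}k=\frac1{4\pi^2}\log\frac{|a_2-a_3|\,|a_4-a_1|}{|a_1-a_2|\,|a_3-a_4|}=\frac1{4\pi^2}\log\frac\chi{1-\chi},$$
where the last step is Ptolemy's identity. The limit of $\hat m$ does not depend on $f$. Letting $W_1$ and $W_3$ shrink, we find that it is \eqref{defm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{layer} and \ref{limit}, the conditional expectation of $e^{-s\Xi}$ given $(\cB_r,h_{\cB_r})$ converges almost surely to $e^{-sm}D(s)$ along a sequence $r\to1$. When $s$ is imaginary, dominated convergence gives \eqref{laplace}. Now $\sum_j\kappa_j(1-\kappa_j)<\infty$, and
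$$D(s)=\prod_j\big(1+(e^s-1)\kappa_j\big)e^{-s\kappa_j}$$
is the Laplace transform of $\sum_j(\xi_j-\kappa_j)$ for all $s\in\C$. This identifies the law of $\Xi$, and proves \eqref{laplace} in general. Formula \eqref{cardy} follows, because for every integer $k$,
$$1_{k\ge1}=\frac12+\frac1{2\pi}\int_0^\pi\frac{\sin((k-1/2)t)}{\sin(t/2)}\,dt,$$
and the integrand is bounded by $2|k|+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dpp}]
We work in $\U$, with an interval $A$ in place of the negative half-line. Let $\beta$ be a continuous function with values in $[-1,0]$, supported in a closed interval disjoint from $\overline A$. For $r$ close to $1$, there are ends of large arcs in both gaps between $A$ and a neighborhood of this interval. The arcs that join these two sets are then all large, and in particular there are finitely many of them. Apply \eqref{gen} in $U_r$, with $\alpha$ the indicator function of the interval that corresponds to $A$. By Lemma \ref{layer} and dominated convergence on the left, and by (ii) and (iii) on the right, we get
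$$\E\prod_y(1+\beta(y))=\det(1+\beta\,C1_AC^*),$$
where $y$ ranges over the final ends of the arcs that start in $A$. So the ends that lie outside $\overline A$ form a determinantal process with kernel $C1_AC^*$. By Andr\'eief's identity, its $k$-point function with respect to arc length is
$$\frac1{k!}\Big(\frac{\cos^2\theta}{\pi^2}\Big)^k\int_{A^k}\Big|\det\Big(\frac1{x_i-y_j}\Big)\Big|^2\,|dx_1|\cdots|dx_k|.$$
This expression is M\"obius covariant, so it holds in the half-plane too. For $A=(-\infty,0)$, it corresponds to the kernel
$$\frac{\cos^2\theta}{\pi^2}\int_{-\infty}^0\frac{dx}{(y-x)(y'-x)}=\frac{\cos^2\theta}{\pi^2}\,\frac{\log(y/y')}{y-y'},$$
and it remains to set $y=e^t$.
\end{proof}

\section{Relation to the sixth Painlev\'e equation}
\label{S5}

We now prove Theorem \ref{pvi}. The idea is that \eqref{gen} is the generating function of the principal minors of a symmetric matrix. Such minors satisfy a hyperdeterminantal relation \cite{HS}, and conformal invariance turns this relation into \eqref{sigma}.

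Since $z>0$ is arbitrary, we can study $F(a_1,a_2,a_3,a_4):=\log\E[z^{-\Xi}]$. We use subscripts for the derivatives of $F$ with respect to the arguments of the corners.

\begin{lemma}\label{cubic}
The function $F$ is smooth, and $F_{124}^2=-4\,F_{12}\,F_{24}\,F_{14}$.
\end{lemma}

\begin{proof}
Let us enlarge $A$ by a short interval $W_1$ adjacent to $a_1$, and $B$ by short intervals $W_2$ and $W_4$ adjacent to $a_2$ and $a_4$. Then $W_1$ is away from $B$, $W_4$ is away from $A$, and $W_2$ is away from the complement of $A$. Take any sequence of alternating boundary values as in Lemma \ref{limit}. On $L^2(\mu)\oplus L^2(\nu)$, define
$$\Sigma:=\begin{pmatrix}0&\hat C^*\\ \hat C&0\end{pmatrix},\qquad V:=\begin{pmatrix}(1-z)1_A&0\\0&1_B\end{pmatrix},\qquad G:=\Sigma(1+V\Sigma)^{-1}.$$
We view $W_1$ as a subset of the first copy of the circle, and $W_2$ and $W_4$ as subsets of the second copy. Their union is denoted by $W$.

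By taking a Schur complement, we see that $\det(1+V\Sigma)=\det(1+(z-1)\hat K)$. We also see that $(1+V\Sigma)^{-1}$ is uniformly bounded, because $1+(z-1)\hat K\ge\min(1,z)$. Hence the self-adjoint operator $G$ converges strongly. Since $\Sigma^2=1$, it satisfies
\begin{equation}\label{resolvent}
G=\Sigma-\Sigma VG,\qquad \Sigma G=1-VG.
\end{equation}
The three blocks of $1_W\Sigma V$ are $1_{W_1}\hat C^*1_B$, $(1-z)1_{W_4}\hat C1_A$, and
$$(1-z)1_{W_2}\hat C1_A=(1-z)1_{W_2}\hat C-(1-z)1_{W_2}\hat C1_{A^c}.$$
Thus $1_W\Sigma V=(1-z)1_{W_2}\Sigma-L$, where $L$ only involves the kernel of $\hat C$ between separated intervals. Inserting this into \eqref{resolvent} and using $1_{W_2}V=0$, we get
$$1_WG1_W=(z-1)1_{W_2}+\hat\cG,\qquad\text{where }\hat\cG:=1_W\Sigma1_W+LG1_W.$$
By fact (iii) in the proof of Lemma \ref{limit}, $\hat\cG$ converges in trace norm to a self-adjoint operator $\cG$, given by the same formula with $C$ in place of $\hat C$.

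Enlarging $A$ and $B$ adds $(1-z)1_{W_1}+1_{W_2}+1_{W_4}$ to $V$. It therefore multiplies $\det(1+V\Sigma)$ by
$$z^{\#\{j\,:\,y_j\in W_2\}}\det(1+c\,\hat\cG),$$
where $c$ is equal to $c_1:=1-z$ on $W_1$, to $c_2:=1/z$ on $W_2$, and to $c_4:=1$ on $W_4$. At the same time, $n_2$ increases by $\#\{j:y_j\in W_2\}$. By \eqref{finitelaplace}, Lemma \ref{limit} and Theorem \ref{main}, the increment of $F$ is therefore exactly
\begin{equation}\label{increment}
\log\det(1+c\,\cG).
\end{equation}
When the intervals $W_k$ are shortened, $\cG$ is simply replaced by its restriction.

The kernel $\cG(p,q)$ is smooth up to the boundary of $W\times W$. Indeed, the formula for $\cG$ shows that $p\mapsto\cG(p,\cdot)$ is smooth with values in $L^2(W)$. By self-adjointness, the same holds in the other variable, so that the kernel belongs to all Sobolev spaces. It follows that \eqref{increment} is a smooth function of the lengths of the $W_k$. As $F$ only depends on $\chi$, it is smooth.

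Let us parametrize the three corners by the $\ell$-measures of the $W_k$, and write $\cG_{kl}:=\cG(a_k,a_l)$. Expanding \eqref{increment} at zero lengths gives
$$F_{kl}=-c_kc_l\,|\cG_{kl}|^2\quad(k\ne l),\qquad F_{124}=2c_1c_2c_4\re(\cG_{12}\,\cG_{24}\,\cG_{41}).$$
So it remains to check that $\cG_{12}\cG_{24}\cG_{41}$ is real. The antilinear involution $Jf(x):=\bar x\overline{f(x)}$ exchanges $\Pi_+$ and $\Pi_-$, so that $JCJ=-C$. Hence $J\oplus(-J)$ commutes with the limits of $\Sigma$ and $V$, and therefore with $\cG$. This means that $\overline{\cG(p,q)}=e(p)\,\cG(p,q)\,\overline{e(q)}$ for a function $e$ of modulus $1$, and the cyclic product is indeed real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pvi}]
The identity of Lemma \ref{cubic} is unchanged when each of its three variables is reparametrized. We can thus work in the half-plane with $a_3=\infty$ and $a_4<a_1<a_2$, so that $\chi=(a_1-a_4)/(a_2-a_4)$. Put $\sigma:=\chi(\chi-1)\,dF/d\chi$. At the point $(a_4,a_1,a_2)=(0,\chi,1)$, the chain rule gives
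$$F_{24}=-\sigma',\qquad F_{14}=\frac{\chi\sigma'-\sigma}{\chi^2},\qquad F_{12}=\frac{\sigma-(\chi-1)\sigma'}{(\chi-1)^2},\qquad F_{124}=-\sigma''.$$
Substituting these values in Lemma \ref{cubic} gives \eqref{sigma}.
\end{proof}

\section{Further questions and remarks}

\begin{enumerate}
\item All our results concern the continuum field. It is natural to expect that \eqref{cardy} with $u=0$ is also the limit of the lattice crossing probabilities studied in \cite{DWW}. We do not prove this. In addition to the convergence of level lines \cite{SS1}, it requires control of the way in which the discrete lines touch the boundary.

\item We have only treated constant boundary values. Formulas \eqref{herglotz} and \eqref{LT} make sense for any boundary values in $[-\lambda,\lambda]$, if $\Phi$ is taken to be the analytic function whose argument is $\pi/(2\lambda)$ times their harmonic extension. We expect Theorem \ref{main} to extend to this setting, with the mean given by the analogue of \eqref{mean}. The method does not apply to boundary values outside $[-\lambda,\lambda]$, because $\Phi$ then no longer has a positive real part.

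\item It would be interesting to identify the monodromy data of the solution of \eqref{sigma} in terms of $u$ and $z$. This should lead to an expansion of \eqref{cardy} in conformal blocks of central charge $1$, and to the constant in its asymptotics for long rectangles.
\end{enumerate}

\end{document}
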